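\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\MM}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\calh}{\mathcal H}
\newcommand{\wall}{\mathfrak w}
\newcommand{\Rk}{\operatorname{Rank}}
\long\def\Restate#1#2{\medskip\par\noindent{\bf #1.} {\it #2}\par\medskip}

\begin{document}

\title[Coarse embeddings and rank]{Coarse embeddings and rank for mapping class groups and CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65; Secondary 20F69, 57K20, 53C35}
\keywords{mapping class group, coarse embedding, regular map, rank, symmetric space}

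\begin{abstract}
We prove that if one mapping class group coarsely embeds in another, then the complexity $3g+p-3$ of the first surface is at most that of the second. We find the largest product of free groups that coarsely embeds in a given mapping class group, and the largest abelian factor that can be added to it. For symmetric spaces, we show that a Euclidean factor in the target cannot make up for missing rank, and that in equal rank the dimension of the Euclidean factor is monotone. All the results hold for regular maps.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the behavior of rank under \emph{coarse embeddings}. These are the coarsely Lipschitz maps for which the distance between two images tends to infinity with the distance between the two points. The basic example is the inclusion of a finitely generated subgroup, however distorted. We work with the larger class of \emph{regular maps} \cite{BST}, that is, Lipschitz maps between graphs of bounded degree whose fibers have bounded cardinality.

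Let $S$ be a connected orientable surface of genus $g$ with $p$ punctures, and assume that its \emph{complexity} $\xi(S)=3g+p-3$ is positive. The complexity is the largest rank of a free abelian subgroup of the mapping class group $\MCG(S)$ \cite{BLM}. It is also the largest dimension of a quasi-flat \cite{BM,Ham}. Hence $\xi(S')\le\xi(S)$ whenever $\MCG(S')$ embeds in $\MCG(S)$, either as a subgroup or quasi-isometrically. Neither argument applies to coarse embeddings, which may crumple a flat. For instance, a horosphere is a coarse copy of $\R^{n}$ in the rank one space $\HH^{n+1}$.

The problem of deciding when rank is nevertheless monotone goes back to Gromov and to Fisher--Whyte. The main progress is due to Bensaid \cite{Ben}. He proved that a product of symmetric spaces of non-compact type and thick Euclidean buildings cannot coarsely embed in a proper cocompact $CAT(0)$ space, or in a mapping class group, of smaller rank. Between symmetric spaces and buildings he also allows a Euclidean factor of dimension one in the domain. This leaves two questions, to which we know of no earlier answer. Is the complexity monotone under coarse embeddings of mapping class groups? Can a Euclidean factor in the target compensate for a lack of rank?

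The first question has a positive answer.

\Restate{Theorem \ref{thm:complexity}}{If there is a regular map $\MCG(S')\to\MCG(S)$, in particular if there is a coarse embedding, then $\xi(S')\le\xi(S)$.}

Bensaid's theorem, applied to a product of free subgroups, gives $\xi(S')\le2\xi(S)$. Another known obstruction is the virtual cohomological dimension, which is monotone under coarse embeddings \cite{Sau} and was computed in \cite{Har}. When $S'$ is a sphere with $p$ punctures and $S$ is closed of genus $g$, that obstruction gives $p\le4g-2$, whereas Theorem \ref{thm:complexity} gives $p\le3g$.

The theorem follows from a sharp statement about products. Let
$$\nu(S)=\left\lfloor\frac{\xi(S)+1}{2}\right\rfloor .$$
This is the rank of the Weil--Petersson metric \cite{BF,BM}.

\Restate{Theorem \ref{thm:products}}{Let $\xi=\xi(S)$ and $\nu=\nu(S)$, and let $a,b\ge0$ and $k\geq1$.

There is a regular map $F_2^k\to\MCG(S)\times\Z^b$ if and only if $k\le\nu$.

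There is a regular map $F_2^\nu\times\Z^a\to\MCG(S)\times\Z^b$ if and only if $a\le\xi-\nu+b$.}

The second question has a negative answer, and more is true in equal rank.

\Restate{Theorem \ref{thm:symmetric}}{Let $X$ and $Y$ be symmetric spaces of non-compact type. If there is a regular map $X\times\R^a\to Y\times\R^b$, then $\Rk(X)\le\Rk(Y)$. If moreover the ranks are equal, then $a\le b$.}

For $Y$ of rank one this is due to Hume, Mackay and Tessera \cite{HMT}, who use Poincar\'e profiles. For coarse embeddings with $b=0$ it is contained in \cite{Ben}. Hume \cite{Hum} has obstructions of a different kind for targets with a Euclidean factor, in terms of the corank. The inequality between ranks extends to all proper cocompact $CAT(0)$ targets (Theorem \ref{thm:cat0}).

\medskip

Our method adapts the argument by which Behrstock and Dru\c{t}u bound from below the higher divergence of mapping class groups \cite[\S3]{BD}. They project onto a flat, using a product of maps to lines, each of which is coarsely locally constant away from a product region. For degree reasons, any disk filling a large sphere in the flat must cover a cube. So a disk that avoids the product region has more than Euclidean volume. We use this in the contrapositive: a disk of Euclidean volume that covers the cube has a definite proportion of its points near the product region. A regular map from $F_2^\nu\times\Z^a$ supplies about $R^a$ such disks of size $R$, and there is room for all of them only if $a$ is small.

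In \cite{BD} the flat and the projections are given in advance, while here they have to be found. We first show that a random orthant in a product of trees has essentially undistorted image, even in the pants graph. The principle that exponential growth forces undistorted directions is also used in \cite{Ben}, and a counting condition close to our Definition \ref{def:small} is used by Genevois \cite{Gen} to exclude $F_2\times F_2$. We then choose the projections by differentiation, in the spirit of \cite{Kir,EMR}.

We do not decide whether a coarse embedding between mapping class groups of equal complexity must be close to a standard one. For quasi-isometric embeddings, see \cite{Bow}.

\medskip

Section \ref{sec:prelim} fixes terminology and lists the facts about mapping class groups that we need. Section \ref{sec:orthants} constructs the orthants and the projections in a general setting. Mapping class groups are treated in Section \ref{sec:mcg}, and $CAT(0)$ spaces in Section \ref{sec:cat0}.

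\section{Preliminaries}\label{sec:prelim}

\subsection{General terminology}

Graphs are connected and, except for curve graphs and pants graphs, have bounded degree. We identify a graph with its vertex set, and give products the sum metric. A finitely generated group is replaced by a Cayley graph, and a proper cocompact geodesic space by a quasi-isometric graph on a separated net.

A map between graphs is \emph{$L$--regular} if it is $L$--Lipschitz and at most $L$--to--one. Coarse embeddings are regular, and so are compositions of regular maps. We write $\beta_D(r)$ for the largest cardinality of a closed ball of radius $r$ in the graph $D$. We say that $D$ has \emph{subexponential growth} if $\beta_D(r)=e^{o(r)}$.

Let $T$ be the rooted binary tree, whose vertices are the finite words in two letters. It embeds quasi-isometrically in $F_2$ and in $\HH^2$.

On $\R^k$ we write $|\cdot|$ for the $\ell^1$--norm and $\|\cdot\|$ for the sup norm. We use the first in the source of a map and the second in the target. A \emph{lattice box} is a product of intervals with integer endpoints. A map to $\R^k$ defined on the integer points of a lattice box has an \emph{affine extension}, which is affine on each simplex of the standard triangulation. It has the same Lipschitz constant as the original map.

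\subsection{Mapping class groups and subsurface projections}

Fix $S$, and write $\xi=\xi(S)$ and $\nu=\nu(S)$. Let $\MM$ be the marking graph of $S$ \cite{MM2}, with metric $d$. It is quasi-isometric to $\MCG(S)$. Every marking has a \emph{base}, which is a pants decomposition. We write $d_\PP(x,y)$ for the distance in the pants graph between the bases of $x$ and $y$.

A \emph{domain} is an isotopy class of connected essential subsurfaces other than pairs of pants. Annuli and $S$ itself are domains. Two distinct domains are either \emph{nested} ($\subsetneq$), \emph{disjoint}, or \emph{overlapping} ($\pitchfork$). An annulus about a boundary curve of $Y$ counts as disjoint from $Y$, and no domain is disjoint from itself.

Each domain $Y$ has a curve graph $\CC(Y)$ and a projection $\pi_Y\colon\MM\to\CC(Y)$, which we make single-valued by arbitrary choices. Let $d_Y(x,y)$ be the distance between $\pi_Y(x)$ and $\pi_Y(y)$. If $Z\subsetneq Y$ or $Z\pitchfork Y$, let $\rho^Z_Y\in\CC(Y)$ be a vertex in the projection of $\partial Z$.

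\begin{thm}\label{thm:background}
There is a constant $E\ge1$, depending only on $S$, such that the following hold for all markings $x,y$ and all domains $Y,Z$.
\begin{enumerate}
\item\label{b:lip} \cite{MM1,MM2} The graph $\CC(Y)$ is $E$--hyperbolic and $\pi_Y$ is $E$--Lipschitz. If $Y$ is an annulus, then $\CC(Y)$ is $(E,E)$--quasi-isometric to $\Z$. If $x$ and $y$ have the same base, and $Y$ is not an annulus about a curve of this base, then $d_Y(x,y)\le E$.

\item\label{b:beh} \cite{Beh} If $Y\pitchfork Z$, then either $\pi_Y(x)$ is within $E$ of $\rho^Z_Y$, or $\pi_Z(x)$ is within $E$ of $\rho^Y_Z$.

\item\label{b:bgi} \cite[Theorem 3.1]{MM2} If $Z\subsetneq Y$ and $d_Z(x,y)>E$, then every geodesic from $\pi_Y(x)$ to $\pi_Y(y)$ passes within $E$ of $\rho^Z_Y$.

\item\label{b:dist} \cite[Theorem 6.12 and \S8]{MM2} Let $K\ge E$. Up to multiplicative and additive errors depending only on $K$ and $S$, the distance $d(x,y)$ is the sum of those $d_Y(x,y)$ that are at least $K$. The same holds for $d_\PP(x,y)$, with the sum restricted to non-annular domains.

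\item\label{b:res} \cite[\S\S5, 6, 8]{MM2}, \cite[\S4]{Bro} There are markings $x=x_0,\dots,x_N=y$ with $N\le E\,d(x,y)$ and $d(x_i,x_{i+1})\le E$, such that $x_i$ and $x_{i+1}$ have different bases for at most $E\,d_\PP(x,y)+E$ values of $i$.

\item\label{b:color} \cite[Proposition 5.8]{BBF} The domains can be colored with finitely many colors so that distinct domains of the same color overlap.
\end{enumerate}
\end{thm}

The sequence in \eqref{b:res} is a resolution of a hierarchy. Its base changes only at steps along geodesics with non-annular support, and the total length of those geodesics is comparable to $d_\PP(x,y)$.

For a geodesic $\gamma\colon[0,\ell]\to\CC(Y)$, let $p_\gamma(u)\in[0,\ell]$ be the parameter of a point of $\gamma$ nearest to $u$. By hyperbolicity we may enlarge $E$ so that the following also hold.
\begin{enumerate}
\item[(a)] The numbers $p_\gamma(u)$ and $p_\gamma(u')$ differ by at most $E$ plus the distance from $u$ to $u'$.
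\item[(b)] If $v$ lies on a geodesic from $u$ to $u'$, then $p_\gamma(v)$ is within $E$ of the interval with endpoints $p_\gamma(u)$ and $p_\gamma(u')$.
\item[(c)] If $p_\gamma(u)\le s-E$ and $p_\gamma(u')\ge s+E$, then every geodesic from $u$ to $u'$ passes within $E$ of $\gamma(s)$.
\end{enumerate}
For a marking $x$ we abbreviate $p_\gamma(\pi_Y(x))$ to $p_\gamma(x)$.

\begin{lem}\label{lem:topology}
\begin{enumerate}
\item\label{t:max} A family of pairwise disjoint non-annular domains has at most $\nu$ members. If it has exactly $\nu$, then the domains disjoint from all its members are the annuli about at most $\xi-\nu$ curves.
\item\label{t:sub} The group $\MCG(S)$ contains $F_2^\nu\times\Z^{\xi-\nu}$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{t:max} Let the family have $k$ members, and let $\Delta$ be the set of their non-peripheral boundary curves. The members are components of $S\setminus\Delta$, so $|\Delta|\ge k-1$. Also $\xi$ is the sum of $|\Delta|$ and the complexities of all the components, so $\xi\ge|\Delta|+k\ge2k-1$. Thus $k\le\nu$. If $k=\nu$, then $|\Delta|\le\xi-\nu$, and by maximality all other components are pairs of pants.

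\eqref{t:sub} There are $\nu$ disjoint domains of complexity one. If $\xi=1$, take $S$. Otherwise cut off $g$ one-holed tori, and choose $\lfloor(g+p-2)/2\rfloor$ disjoint four-holed spheres in the planar surface that remains. Extend their boundaries to a multicurve whose other complementary components are pairs of pants. This multicurve has $\xi-\nu$ curves. Add two intersecting curves in each of the $\nu$ domains. By \cite{Kob}, high powers of the Dehn twists about all these curves generate the right-angled Artin group of their disjointness graph, which is $F_2^\nu\times\Z^{\xi-\nu}$.
\end{proof}

\section{Random orthants and projections}\label{sec:orthants}

In this section $Z$ is a graph with metric $d$, and $d'$ is a pseudo-metric on $Z$.

\begin{defn}\label{def:small}
We say that $d'$ has \emph{small fibers} if for every $\eta>0$ there are $\varepsilon>0$ and $r_0$ such that, for all $x\in Z$ and $r\ge r_0$,
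$$\#\{y\in Z\ ;\ d(x,y)\le r,\ d'(x,y)\le\varepsilon r\}\le e^{\eta r}.$$
\end{defn}

Since $Z$ has bounded degree, $d$ itself has small fibers. If $d'$ has small fibers and $D$ has subexponential growth, then the pull-back of $d'$ to $Z\times D$ has small fibers.

An \emph{orthant} is a map $\iota\colon\N^k\to T^k$ that is a product of $k$ geodesic rays starting at the root. It is an isometric embedding.

\begin{lem}\label{lem:orthant}
Suppose that $d'$ has small fibers and that $g\colon T^k\to Z$ is regular. There are $c,C>0$ such that for every large $R$ some orthant $\iota$ satisfies
$$d'(g\iota(u),g\iota(v))\ge c\,|u-v|$$
for all integer points $u,v\in[0,R]^k$ with $|u-v|\ge C\log R$.
\end{lem}

\begin{proof}
Let $g$ be $L$--regular. Take $\varepsilon$ and $r_0$ corresponding to $\eta=(\log2)/(2kL)$, and let $c=\varepsilon L$. Choose all the letters of the $k$ rays independently and uniformly at random.

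Fix $u,v$ with $m=|u-v|\ge r_0$. After exchanging them if necessary, we have $v_i-u_i\ge m/k$ for some $i$. Condition on $\iota(u)$. Then $\iota(v)$ takes any given value with probability at most $2^{-m/k}$. We always have $d(g\iota(u),g\iota(v))\le Lm$. Hence at most $Le^{\eta Lm}=L2^{m/(2k)}$ values of $\iota(v)$ violate the required inequality. The inequality therefore fails with probability at most $L2^{-m/(2k)}$.

There are at most $(R+1)^{2k}$ pairs $u,v$. For $C$ large, the sum of these probabilities over the pairs with $m\ge C\log R$ is less than one.
\end{proof}

A family $\calh$ of functions $Z\to\R$ \emph{detects} $d'$ if there is $\lambda\geq1$ with two properties. First, all members of $\calh$ are $\lambda$--Lipschitz for $d$. Second, for all $x,y\in Z$ some $h\in\calh$ satisfies $|h(x)-h(y)|\ge\lambda^{-1}d'(x,y)-\lambda$.

The next proposition provides our substitute for the projection onto a flat.

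\begin{prop}\label{prop:degree}
Suppose that $d'$ has small fibers, that $\calh$ detects $d'$, and that $g\colon T^k\to Z$ is regular. There is $\sigma>0$ such that, for infinitely many integers $R$, one can find
\begin{itemize}
\item an orthant $\iota$ and a lattice box $Q\subset[0,R]^k$,
\item a map $\Phi=(h_1,\dots,h_k)\colon Z\to\R^k$ with all $h_i\in\calh$,
\item a cube $I\subset\R^k$ of side $2\sigma R$, with sides parallel to the axes,
\end{itemize}
with the following property. Let $G_0\colon Q\to\R^k$ be the affine extension of $\Phi g\iota$. Then $G_0(\partial Q)$ is at distance at least $2\sigma R$ from $I$, and $G_0$ has degree $\pm1$ over $I$.

In particular, every continuous $G\colon Q\to\R^k$ with $\|G-G_0\|\le\sigma R$ has degree $\pm1$ over $I$, and so covers $I$.
\end{prop}

\begin{proof}
For each large $R$ let $\iota_R$ be given by Lemma \ref{lem:orthant}. Let $\alpha=(p,q)$ be a pair of rational points of $[0,1]^k$. Choose $h_{\alpha,R}\in\calh$ as in the definition of detection, for the points $g\iota_R(\lfloor Rp\rfloor)$ and $g\iota_R(\lfloor Rq\rfloor)$. Let $H$ be the affine extension of $h_{\alpha,R}\,g\iota_R$, and put
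$$\phi_{\alpha,R}(x)=\frac{H(Rx)-H(0)}{R},\qquad x\in[0,1]^k .$$
These functions are uniformly Lipschitz. Along a subsequence of values of $R$, they converge uniformly to a function $\phi_\alpha$, for every $\alpha$. We have $|\phi_\alpha(p)-\phi_\alpha(q)|\ge c'|p-q|$, with $c'=c/\lambda$. By continuity,
\begin{equation}\label{eq:bilip}
\sup_\alpha|\phi_\alpha(x)-\phi_\alpha(y)|\ge c'|x-y|\qquad\text{for all }x,y\in[0,1]^k.
\end{equation}

By Rademacher's theorem, at almost every $x$ all the $\phi_\alpha$ are differentiable. At such a point, $N_x(e)=\sup_\alpha|D\phi_\alpha(x)e|$ is a seminorm on $\R^k$. Fix a unit vector $e$. On almost every line parallel to $e$, inequality \eqref{eq:bilip} shows that the average of $N_x(e)$ over each segment is at least $c'$. Hence $N_x(e)\ge c'$ for almost every $x$. Letting $e$ run through a countable dense set of unit vectors, we find an interior point $x$ at which $N_x$ is a norm. So there are $\alpha_1,\dots,\alpha_k$ such that $\phi=(\phi_{\alpha_1},\dots,\phi_{\alpha_k})$ has invertible derivative $A$ at $x$.

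Choose $\rho>0$ so that the cube $\|y-x\|\le2\rho$ lies in $[0,1]^k$ and, on this cube,
$$\|\phi(y)-\phi(x)-A(y-x)\|\le\tfrac12\|A(y-x)\| .$$
Choose $\sigma>0$ so that $\|Ae\|\ge8\sigma$ whenever $\|e\|\ge\rho$.

Let $R$ be large and in the subsequence. Take a lattice box $Q$ such that $Q/R$ lies between the cubes of center $x$ and radii $\rho$ and $2\rho$. On $\partial Q/R$, the straight line homotopy from $y\mapsto\phi(x)+A(y-x)$ to $\phi$ stays at distance at least $4\sigma$ from $\phi(x)$. The map $(\phi_{\alpha_1,R},\dots,\phi_{\alpha_k,R})$ is within $\sigma$ of $\phi$. So it sends $\partial Q/R$ to distance at least $3\sigma$ from $\phi(x)$, and has degree $\pm1$ over the cube of center $\phi(x)$ and radius $\sigma$. Take $\iota=\iota_R$ and $h_i=h_{\alpha_i,R}$, and undo the rescaling and the translation.
\end{proof}

\section{Regular maps to mapping class groups}\label{sec:mcg}

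\begin{thm}\label{thm:complexity}
Let $S$ and $S'$ be surfaces of positive complexity. If there is a regular map $\MCG(S')\to\MCG(S)$, then $\xi(S')\le\xi(S)$.
\end{thm}

\begin{thm}\label{thm:products}
Let $a,b\ge0$ and $k\ge1$. There is a regular map $F_2^k\to\MCG(S)\times\Z^b$ if and only if $k\le\nu$. There is a regular map $F_2^\nu\times\Z^a\to\MCG(S)\times\Z^b$ if and only if $a\le\xi-\nu+b$.
\end{thm}

Both theorems are consequences of the following proposition.

\begin{prop}\label{prop:main}
Let $W$ and $D$ be graphs, with $D$ of subexponential growth, and let $w_0\in W$. Let $f\colon T^k\times W\to\MM\times D$ be a regular map.
\begin{enumerate}
\item\label{m:rank} We have $k\le\nu$.
\item\label{m:growth} If $k=\nu$, then there are $\tau,C>0$ such that, for infinitely many integers $R$,
$$|B_W(w_0,\tau R)|\le C\,R^{\xi-\nu}\,\beta_D(CR).$$
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:complexity} and \ref{thm:products}]
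The conditions in Theorem \ref{thm:products} are sufficient by Lemma \ref{lem:topology}\eqref{t:sub}. They are necessary by Proposition \ref{prop:main}, applied with $D=\Z^b$ and with $W$ a point or $\Z^a$.

For Theorem \ref{thm:complexity}, let $\xi'=\xi(S')$ and $\nu'=\nu(S')$. Restricting to a subgroup gives a regular map $F_2^{\nu'}\times\Z^{\xi'-\nu'}\to\MCG(S)$. Hence $\nu'\le\nu$. If $\nu'<\nu$, then $\xi'\le2\nu'\le2\nu-2<\xi$. If $\nu'=\nu$, then $\xi'-\nu\le\xi-\nu$.
\end{proof}

It remains to prove the proposition. We check that $d_\PP$ has small fibers, construct functions that detect it, and then run the covering argument.

\subsection{Counting markings}

\begin{lem}\label{lem:twists}
For every $M$ there is $C$ with the following property. Let $A\subset\MM$ lie in a ball of radius $r$. Suppose that $\pi_Y(A)$ has diameter at most $M$ for all domains $Y$, with the exception of $j\le\xi$ annuli. Then $|A|\le C(r+1)^j$.
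\end{lem}

\begin{proof}
By Theorem \ref{thm:background}\eqref{b:lip}, the projection of $A$ to each exceptional annulus is covered by $O(r+1)$ sets of uniformly bounded diameter. So $A$ is a union of $O((r+1)^j)$ subsets, each having bounded projection to every domain. By Theorem \ref{thm:background}\eqref{b:dist}, with a large threshold, these subsets have bounded diameter. They therefore have bounded cardinality.
\end{proof}

\begin{lem}\label{lem:pants}
The pseudo-metric $d_\PP$ on $\MM$ has small fibers.
\end{lem}

\begin{proof}
Let $d(x,y)\le r$ and $d_\PP(x,y)\le\varepsilon r$, and put $m=\lfloor E\varepsilon r+E\rfloor$. Join $x$ to $y$ as in Theorem \ref{thm:background}\eqref{b:res}. Repeating $y$ if necessary, cut the sequence into exactly $m+1$ runs, each consisting of consecutive markings with a common base. Let the $i$--th run have $n_i+1$ terms, with $\sum n_i\le Er$.

Suppose that $n_i$ and the first term of the $i$--th run are given. By Theorem \ref{thm:background}\eqref{b:lip} and Lemma \ref{lem:twists}, there are $O((n_i+1)^\xi)$ possibilities for its last term. The same is then true for the first term of the next run. Hence there is $C$, depending only on $S$, such that for every $\theta>0$ the number of possible $y$ is at most
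$$\sum_{n_0+\dots+n_m\le Er}\ \prod_{i=0}^mC(n_i+1)^\xi\ \le\ e^{\theta Er}\Big(\sum_{n\ge0}C(n+1)^\xi e^{-\theta n}\Big)^{m+1}.$$
Given $\eta$, take $\theta=\eta/(2E)$. For $\varepsilon$ small and $r$ large, the right-hand side is at most $e^{\eta r}$.
\end{proof}

\subsection{Walls and height functions}

A \emph{wall} is a triple $\wall=(Y,\gamma,s)$, where $Y$ is a non-annular domain, $\gamma\colon[0,\ell]\to\CC(Y)$ is a geodesic, and $s\in[0,\ell]$. Its two \emph{sides} are
$$\wall^-=\{x\in\MM\ ;\ p_\gamma(x)\le s-4E\},\qquad\wall^+=\{x\in\MM\ ;\ p_\gamma(x)\ge s+4E\}.$$
Two walls \emph{cross} if each side of the first meets each side of the second. A marking $x$ is \emph{$K$--close} to $\wall$ if the ball $B(x,K)$ meets both sides of $\wall$.

\begin{lem}\label{lem:wall}
Let $\wall=(Y,\gamma,s)$ be a wall and let $Z$ be a domain.
\begin{enumerate}
\item\label{w:up} Suppose that $Z=Y$, $Y\subsetneq Z$ or $Y\pitchfork Z$. There is a point $v\in\CC(Z)$ such that, for all $x\in\wall^-$ and $y\in\wall^+$, every geodesic from $\pi_Z(x)$ to $\pi_Z(y)$ passes within $E$ of $v$.
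\item\label{w:down} Suppose that $Z\subsetneq Y$. Then one of the two sides of $\wall$ has projection to $\CC(Z)$ of diameter at most $E$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{w:up} If $Z=Y$, take $v=\gamma(s)$ and use (c). Otherwise take $v=\rho^Y_Z$, and note that $d_Y(x,y)\ge7E$ by (a). If $Y\subsetneq Z$, use Theorem \ref{thm:background}\eqref{b:bgi}. If $Y\pitchfork Z$, then one of $\pi_Y(x)$ and $\pi_Y(y)$ is farther than $E$ from $\rho^Z_Y$. By Theorem \ref{thm:background}\eqref{b:beh}, the corresponding endpoint of the geodesic is within $E$ of $v$.

\eqref{w:down} By symmetry, assume that $p_\gamma(\rho^Z_Y)\ge s$. By (a), we have $p_\gamma\ge s-2E$ on the $E$--neighborhood of $\rho^Z_Y$. Let $x,x'\in\wall^-$. By (b), we have $p_\gamma\le s-3E$ on a geodesic from $\pi_Y(x)$ to $\pi_Y(x')$. So $d_Z(x,x')\le E$ by Theorem \ref{thm:background}\eqref{b:bgi}.
\end{proof}

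\begin{lem}\label{lem:cross}
\begin{enumerate}
\item\label{c:disj} Walls that cross have disjoint domains.
\item\label{c:count} For every $K\geq1$ there is $C$ with the following property. Given $\nu$ pairwise crossing walls, a ball of radius $r$ in $\MM$ contains at most $C(r+1)^{\xi-\nu}$ markings that are $K$--close to all of them.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{c:disj} Suppose that $\wall=(Y,\gamma,s)$ and $\wall'=(Z,\gamma',s')$ cross, and that $Y$ and $Z$ are not disjoint. After exchanging the walls, we may assume that Lemma \ref{lem:wall}\eqref{w:up} applies. Let $v$ be the point it provides. Choose $x\in\wall^-$ and $y\in\wall^+$, both on the positive side of $\wall'$. By (b), we have $p_{\gamma'}\ge s'+3E$ on a geodesic from $\pi_Z(x)$ to $\pi_Z(y)$. By (a), it follows that $p_{\gamma'}(v)\ge s'+E$. The negative side of $\wall'$ gives $p_{\gamma'}(v)\le s'-E$ in the same way, a contradiction.

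\eqref{c:count} Let $A$ be the set of markings in question, and let $Z$ be a domain that is not disjoint from the domain of one of the walls. In case \eqref{w:up} of Lemma \ref{lem:wall}, the set $\pi_Z(A)$ lies within $3EK+E$ of $v$. In case \eqref{w:down}, it lies within $EK$ of a set of diameter at most $E$. Either way its diameter is at most $8EK$. By \eqref{c:disj} and Lemma \ref{lem:topology}\eqref{t:max}, the remaining domains are at most $\xi-\nu$ annuli. Now apply Lemma \ref{lem:twists}.
\end{proof}

The functions constructed next use the time order on overlapping domains from \cite{MM2}. We include the short argument.

\begin{lem}\label{lem:height}
There is a family $\calh$ of $2E$--Lipschitz functions on $\MM$ that detects $d_\PP$ and has the following property. For all $h\in\calh$ and all $t$ with $\inf h<t<\sup h$, there is a wall $\wall=\wall(h,t)$ such that
$$\{h\le t-4E\}\subset\wall^-\qquad\text{and}\qquad\{h\ge t+4E\}\subset\wall^+ .$$
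\end{lem}

\begin{proof}
Fix markings $a,b$ and one of the colors of Theorem \ref{thm:background}\eqref{b:color}. Consider the finitely many non-annular domains $Y$ of this color with $\ell_Y=d_Y(a,b)\ge100E$. For each of them choose a geodesic $\gamma_Y$ from $\pi_Y(a)$ to $\pi_Y(b)$, and write $p_Y=p_{\gamma_Y}$. Let $q_Y(x)$ be the point of $[0,\ell_Y-20E]$ nearest to $p_Y(x)-10E$. Put
$$h=\sum_Yq_Y,$$
and let $\calh$ consist of all these functions.

We have $h(a)=0$ and $h(b)\ge\frac12\sum\ell_Y$. Sum over the colors and apply Theorem \ref{thm:background}\eqref{b:dist}. This shows that $h(b)-h(a)$ is bounded below by a fixed increasing affine function of $d_\PP(a,b)$, for at least one color.

For distinct $Y,Z$ in our collection, write $Y\prec Z$ if
\begin{equation}\label{eq:order}
p_Y(x)\ge\ell_Y-3E\quad\text{or}\quad p_Z(x)\le3E,\qquad\text{for every }x\in\MM .
\end{equation}
We claim that $\prec$ is a total order. By Theorem \ref{thm:background}\eqref{b:beh} we may assume, after exchanging $Y$ and $Z$, that $\pi_Z(a)$ is within $E$ of $\rho^Y_Z$. Then $\pi_Z(b)$ is not, so $\pi_Y(b)$ is within $E$ of $\rho^Z_Y$. Applying Theorem \ref{thm:background}\eqref{b:beh} to $x$ gives $d_Y(x,b)\le2E$ or $d_Z(x,a)\le2E$. By (a), this implies \eqref{eq:order}. So any two domains of the collection are comparable.

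Each $p_Z$ is $2E$--Lipschitz on $\MM$, so some marking $x$ has $3E<p_Z(x)<\ell_Z-3E$. At this marking $p_Y(x)\ge\ell_Y-3E$ for all $Y\prec Z$, and $p_U(x)\le3E$ for all $U\succ Z$. It follows that no domain satisfies both relations, and that $Y\prec Z\prec U$ excludes $U\prec Y$. The claim is proved.

Let $x,x'$ be adjacent markings. If $q_Y(x)\ne q_Y(x')$, then $8E<p_Y(x)<\ell_Y-8E$. By \eqref{eq:order} this happens for at most one $Y$. Hence $h$ is $2E$--Lipschitz, and $\calh$ detects $d_\PP$.

List the domains as $Y_1\prec\dots\prec Y_n$, and put $t_i=\sum_{j\le i}(\ell_{Y_j}-20E)$. By \eqref{eq:order}, if $q_{Y_i}(x)>0$ then all the earlier $q_{Y_j}(x)$ are maximal. Therefore $q_{Y_i}(x)=h(x)-t_{i-1}$ whenever $t_{i-1}\le h(x)\le t_i$. Given $t$, choose $i$ with $t_{i-1}\le t\le t_i$, and let
$$\wall(h,t)=(Y_i,\gamma_{Y_i},s),\qquad s=t-t_{i-1}+10E .$$
Suppose that $h(x)\ge t+4E$. If $h(x)\le t_i$, then $q_{Y_i}(x)>0$, and so $p_{Y_i}(x)\ge q_{Y_i}(x)+10E\ge s+4E$. If $h(x)>t_i$, then some later $q_{Y_j}(x)$ is positive, and \eqref{eq:order} gives $p_{Y_i}(x)\ge\ell_{Y_i}-3E\ge s+7E$. In both cases $x\in\wall^+$. The other inclusion is symmetric.
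\end{proof}

\subsection{The covering argument}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $f=(f_1,f_2)$ be $L$--regular. We apply Proposition \ref{prop:degree} to $Z=\MM\times D$ and $g=f(\cdot,w_0)$, with $d_\PP$ and $\calh$ pulled back from $\MM$. Lemmas \ref{lem:pants} and \ref{lem:height} show that its hypotheses hold. We obtain $\sigma$, and for arbitrarily large $R$ we obtain $\iota$, $Q$, $\Phi=(h_1,\dots,h_k)$ and $I$. No constant below depends on $R$, which we always assume to be large.

Let $\Lambda=2EL$ and $\tau=\sigma/\Lambda$. For $w\in B_W(w_0,\tau R)$ and an integer point $u\in Q$, put
$$x(u,w)=f_1(\iota(u),w)\in\MM .$$
Let $G_w$ be the affine extension of $u\mapsto\Phi(x(u,w))$. It is $\Lambda$--Lipschitz and within $\sigma R$ of $G_0$. Hence $G_w(Q)\supset I$. Let $I'$ and $I''$ be the cubes concentric with $I$ whose sides are one half and one quarter as long.

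\medskip

{\bf Step 1.} \emph{For each $t\in I'$, the walls $\wall(h_i,t_i)$, $1\le i\le k$, are defined and pairwise cross.}

Every point of $I$ is within $k\Lambda$ of $\Phi(\MM)$. For each $e\in\{\pm1\}^k$, the point $t+(k\Lambda+4E)e$ lies in $I$. So some marking $x$ satisfies $e_i(h_i(x)-t_i)\ge4E$ for all $i$. The claim follows from Lemma \ref{lem:height}.

By Lemma \ref{lem:cross}\eqref{c:disj}, there are $k$ pairwise disjoint non-annular domains. Lemma \ref{lem:topology}\eqref{t:max} gives $k\le\nu$, which is part \eqref{m:rank}. From now on $k=\nu$.

\medskip

Call a marking \emph{$K$--central} if, for some integer point $t\in I'$, it is $K$--close to all the walls $\wall(h_i,t_i)$.

\medskip

{\bf Step 2.} \emph{There are $K,c>0$ such that, for every $w\in B_W(w_0,\tau R)$, the marking $x(u,w)$ is $K$--central for at least $cR^k$ integer points $u\in Q$.}

Let $n\le R$ be a positive integer, to be fixed shortly. Subdivide $Q$ into at most $(2R/n)^k$ lattice boxes with sides at most $n$. The image of each box under $G_w$ has diameter at most $\Lambda kn$. Call a box \emph{thin} if some coordinate of $G_w$ varies by at most $10E$ on it, and \emph{thick} otherwise. The images of the thin boxes have total volume at most
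$$\Big(\frac{2R}{n}\Big)^k\cdot10E\,(\Lambda kn)^{k-1}=10E\cdot2^k(\Lambda k)^{k-1}\,\frac{R^k}{n}.$$
The volume of $I''$ is $(\sigma R/2)^k$. So we can fix $n$, independently of $R$ and $w$, such that the thin boxes cover at most half of $I''$. The rest of $I''$ is covered by thick boxes, and each of these covers volume at most $(\Lambda kn)^k$. Hence at least $cR^k$ thick boxes have image meeting $I''$, for a constant $c>0$.

Consider one such box, and let $u$ be its corner with least coordinates. For each $i$, the $i$--th coordinate of $G_w$ attains its minimum and its maximum on the box at integer points, and these values differ by more than $10E$. Choose an integer $t_i$ between them, at distance at least $4E$ from both. The point $t=(t_1,\dots,t_k)$ is within $\Lambda kn$ of $I''$, so it lies in $I'$. By Lemma \ref{lem:height}, the marking $x(u,w)$ is $K$--close to every $\wall(h_i,t_i)$, with $K=Lkn$. Different boxes give different points $u$.

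\medskip

{\bf Step 3.} \emph{Counting.}

All the points $f(\iota(u),w)$ under consideration lie within $r=L(k+\tau)R$ of $f(\iota(0),w_0)$. The cube $I'$ contains $O(R^\nu)$ integer points. By Step 1 and Lemma \ref{lem:cross}\eqref{c:count}, a ball of radius $r$ in $\MM$ therefore contains $O(R^\nu\cdot R^{\xi-\nu})$ markings that are $K$--central.

By Step 2, there are at least $cR^\nu|B_W(w_0,\tau R)|$ pairs $(u,w)$ for which $x(u,w)$ is $K$--central. Since $\iota$ is injective and $f$ is at most $L$--to--one, we get
$$cR^\nu\,|B_W(w_0,\tau R)|\le L\cdot O(R^{\xi})\cdot\beta_D(r).$$
This is part \eqref{m:growth}.
\end{proof}

\section{Regular maps to $CAT(0)$ spaces}\label{sec:cat0}

For $CAT(0)$ targets, the inequality between ranks needs only the random orthants.

\begin{thm}\label{thm:cat0}
Let $Y$ be a proper cocompact $CAT(0)$ space, and let $D$ be a graph of subexponential growth. If there is a regular map $T^k\to Y\times D$, then $Y$ contains a $k$--dimensional flat.
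\end{thm}

\begin{proof}
The pull-back to $Y\times D$ of the metric of $Y$ has small fibers. Apply Lemma \ref{lem:orthant}, project to $Y$, rescale by $1/R$ and take an ultralimit. The result is a bi-Lipschitz embedding of $[0,1]^k$ in an asymptotic cone of $Y$. By \cite[Theorems A and C]{Kle}, the largest topological dimension of a compact subset of such a cone equals the largest dimension of a flat in $Y$.
\end{proof}

\begin{thm}\label{thm:symmetric}
Let $X$ and $Y$ be symmetric spaces of non-compact type. If there is a regular map $X\times\R^a\to Y\times\R^b$, then $\Rk(X)\le\Rk(Y)$. If moreover the ranks are equal, then $a\le b$.
\end{thm}

The following lemma is a weak form of a theorem of Bensaid and Nguyen \cite{BN}, which extends work of Fisher and Whyte \cite{FW}. We give a proof for completeness.

\begin{lem}\label{lem:planes}
If $X$ is a symmetric space of non-compact type and of rank $k$, then $(\HH^2)^k$, and hence $T^k$, coarsely embeds in $X$.
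\end{lem}

\begin{proof}
We may assume that $X$ is irreducible. Let $\mathfrak a$ be a Cartan subspace and let $\theta$ be a longest restricted root. Every root $\beta\ne\pm\theta$ has $\langle\beta,\theta^\vee\rangle\in\{0,\pm1\}$. The roots $\beta\ne\theta/2$ with $\langle\beta,\theta^\vee\rangle=1$ come in pairs $\{\beta,\theta-\beta\}$. Let $\Psi$ consist of $\theta$ and one root from each pair. The sum of two distinct elements of $\Psi$ pairs with $\theta^\vee$ to at least $2$ and differs from $\theta$. So it is neither zero nor a root.

The span $V$ of $\Psi$ contains all roots not orthogonal to $\theta$. Let $\beta'$ be a root orthogonal to $\theta$ but not to $V$. Reflecting a suitable element of $\Psi$ in $\beta'$ shows that $\beta'\in V$. By irreducibility $V=\mathfrak a^*$.

Choose a basis $\beta_1,\dots,\beta_k$ in $\Psi$, and a non-zero root vector for each $\beta_i$. These vectors commute. Together with $\mathfrak a$ they span the direct sum of $k$ copies of the non-abelian Lie algebra of dimension two. The corresponding group is a closed simply connected subgroup of an Iwasawa subgroup $AN$. It has a left-invariant metric isometric to $(\HH^2)^k$, and its orbit map to $X$ is a coarse embedding.
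\end{proof}

We also use the linear isoperimetric inequality at the rank, stated by Gromov \cite[\S5.D]{Gro} and proved by Leuzinger \cite{Leu}. It says that if $Y$ is a symmetric space of non-compact type and of rank $k$, then every Lipschitz $k$--sphere $z$ in $Y$ bounds a Lipschitz chain of volume at most $C(\operatorname{Vol}(z)+1)$, where $C$ depends only on $Y$.

\begin{proof}[Proof of Theorem \ref{thm:symmetric}]
The inequality between ranks follows from Lemma \ref{lem:planes} and Theorem \ref{thm:cat0}. Suppose that both ranks equal $k$. By Lemma \ref{lem:planes} there is a regular map $f=(f_1,f_2)\colon T^k\times\Z^a\to Y\times\Z^b$, where $f_1$ takes its values in a separated net of $Y$.

The metric of $Y$ is detected by the distance functions to points. Apply Proposition \ref{prop:degree} to $g=f(\cdot,0)$ with this family. We obtain $\sigma$, and for arbitrarily large $R$ we obtain $\iota$, $Q$, $\Phi$ and $I$. Each coordinate of $\Phi$ is a $1$--Lipschitz function defined on all of $Y$.

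For $w\in\Z^a$, extend $u\mapsto f_1(\iota(u),w)$ to a map $g_w\colon Q\to Y$, by geodesic coning over the simplices of the standard triangulation. These maps are uniformly Lipschitz, and $g_w$ is at distance $O(|w|+1)$ from $g_0$. Join $g_0|_{\partial Q}$ to $g_w|_{\partial Q}$ by the geodesic homotopy. We can fix $\tau>0$ so that the following hold for $R$ large and $|w|\le\tau R$. The map $\Phi g_w$ is within $\sigma R$ of $G_0$, and the image under $\Phi$ of the homotopy misses $I$.

The maps $g_0$ and $g_w$ and the homotopy form a Lipschitz $k$--sphere of volume $O(R^k)$. It bounds a Lipschitz chain $\mathfrak c$ of volume $O(R^k)$.

Let $\psi=(\psi_1,\dots,\psi_k)$ be $\Phi$ followed by the coordinatewise nearest point retraction onto $I$. Let $J_w$ be the Jacobian determinant of $\psi g_w$. It is uniformly bounded. Since $\Phi g_w$ has degree $\pm1$ over $I$,
$$\Big|\int_QJ_w\Big|=(2\sigma R)^k .$$
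For $K>0$, let $\chi(y)=\min\{1,d(y,g_0(Q))/K\}$. Apply Stokes' formula on $\mathfrak c$ to $\chi\,d\psi_1\wedge\dots\wedge d\psi_k$. The disk $g_0$ contributes nothing, because $\chi$ vanishes on it. The homotopy contributes nothing, because near each of its points some $\psi_i$ is constant. Hence
$$\Big|\int_Q(\chi\circ g_w)\,J_w\Big|\le\frac{\operatorname{Vol}(\mathfrak c)}{K}=\frac{O(R^k)}{K}.$$
Fix $K$, independently of $R$ and $w$, so that the right-hand side is at most $\frac12(2\sigma R)^k$. Then the set on which $\chi\circ g_w<1$ has measure at least $cR^k$, for a constant $c>0$. After decreasing $c$, it follows that $f_1(\iota(u),w)$ lies within a fixed distance of $g_0(Q)$ for at least $cR^k$ integer points $u\in Q$.

This neighborhood of $g_0(Q)$ contains $O(R^k)$ points of the net. The points $f_2(\iota(u),w)$ lie in a ball of radius $O(R)$ in $\Z^b$. Summing over $|w|\le\tau R$ and using the bound on the fibers of $f$, we obtain $R^{k+a}=O(R^{k+b})$ for arbitrarily large $R$. Therefore $a\le b$.
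\end{proof}

When the ranks differ there is no such restriction on $a$, since $X\times\R^a$ coarsely embeds in $X\times\HH^{a+1}$.

\end{document}
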